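\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\rmax}{\operatorname{\widetilde{max}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\textup{(\roman*)},itemsep=3pt}

\title[Transcendental Mori theory by Ricci flow]{Transcendental Mori theory on complete K\"ahler manifolds by Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
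We determine the maximal existence time of the K\"ahler-Ricci flow on a complete K\"ahler manifold of bounded geometry, for an arbitrary K\"ahler class. It is the first time at which a rational curve, in the manifold or in one of its limits at infinity, reaches zero area. This extends Mori's theorem to a setting with neither compactness nor a polarization. Perelman's pseudolocality theorem supplies the positivity that, for a line bundle, would come from holomorphic sections.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

In the analytic minimal model program of Song and Tian \cite{ST}, each finite time singularity of the K\"ahler-Ricci flow is expected to carry out one step of the birational classification. On a compact K\"ahler manifold the first singularity is now well understood. Its time is the nef threshold of the initial class, by Tian and Zhang \cite{TZ}. The class reached at that time defines a Mori contraction, by Hacon and Xie \cite{HX}. Starting from this contraction, Jian and Song proved the Type I bound for the scalar curvature \cite{JS1}, and then diameter estimates and Gromov-Hausdorff convergence \cite{JS2}.

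These estimates take birational geometry as an input. One would like to reverse the logic, and have the flow explain why its singularities come from rational curves. On a projective manifold the existence of these curves is Mori's theorem \cite{Mori}, proved by reduction to positive characteristic. The transcendental case is much more recent. H\"oring and Peternell \cite{HoP} settled it in dimension three. In general it follows from the subadjunction arguments of Cao and H\"oring \cite{CH} and of Hacon and P\u{a}un \cite{HP}, combined with Ou's characterization of uniruled K\"ahler manifolds \cite{Ou}. An analytic approach through holomorphic discs was recently given by Li, Sun, Wang and Zhou \cite{LSWZ}. These results concern compact spaces.

On a complete manifold of bounded curvature, the flow was constructed by Shi \cite{Shi1} and is unique by Chen and Zhu \cite{CZ}. Lott and Zhang \cite{LZ} characterized its existence time by the existence of a bounded potential, and computed it for a class of cusp metrics on quasiprojective manifolds. Their general criterion does not identify a geometric obstruction. Long time existence has been proved under sign conditions on the curvature or under symmetry assumptions; see for example \cite{Shi2,CLT,HLTT}.

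\bigskip

Let $(X,\omega_0)$ be a complete K\"ahler manifold of complex dimension $n$, possibly with countably many components. We say that it has \emph{bounded geometry} if its injectivity radius has a positive lower bound and each covariant derivative $\nabla^k\Rm$, $k\ge0$, is bounded. Let
\begin{equation}\label{eq:flow}
 \frac{\partial\omega}{\partial t}=-\Ric(\omega),\qquad
 \omega(0)=\omega_0,\qquad 0\le t<T\le\infty,
\end{equation}
be the maximal solution whose curvature is bounded on compact time intervals.

A singularity of \eqref{eq:flow} might form at spatial infinity. We therefore call $(Y,\omega,y)$ a \emph{limit} of $X$ if it is the smooth pointed Cheeger-Gromov limit, complex structures included, of $(X,\omega_0,x_i)$ for some points $x_i\in X$. Every sequence of points has a subsequence which defines a limit. Each component of $X$ is a limit. If $X$ is connected and has a cocompact group of holomorphic isometries, then every limit is isomorphic to $X$.

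Our main theorem identifies $T$.

\begin{theorem}\label{thm:main}
Let $(X,\omega_0)$ be a complete K\"ahler manifold of bounded geometry. Then
\begin{equation}\label{eq:main}
 T=\inf\ \frac{\int_\Sigma\omega}{2\pi(-K_Y\cdot\Sigma)},
\end{equation}
where $(Y,\omega)$ ranges over the limits of $X$, and $\Sigma$ over the rational curves in $Y$ with $K_Y\cdot\Sigma<0$. The infimum of the empty set is $\infty$. If $T<\infty$, the infimum is attained by a curve with $-K_Y\cdot\Sigma\le2n$.
\end{theorem}

The class of $\omega_0$ is arbitrary, and $X$ need not carry any positive line bundle. For compact $X$ the theorem recovers Mori's theorem for K\"ahler manifolds, by a proof which uses none of \cite{HP,Ou,HX}.

When $T<\infty$, we call a rational curve $\Sigma\subset Y$ \emph{extremal} if it attains \eqref{eq:main} and $-K_Y\cdot\Sigma\le2n$. The extremal curves in $X$ itself account exactly for the points at which the limiting class degenerates.

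\begin{theorem}\label{thm:locus}
In Theorem~\ref{thm:main}, suppose that $X$ is connected and $T<\infty$. For each $x\in X$, exactly one of the following holds.
\begin{enumerate}
\item An extremal curve in $X$ passes through $x$.
\item There is a quasi-plurisubharmonic function $\psi$, bounded above, such that the current $\omega_0-T\Ric(\omega_0)+\ddbar\psi$ is positive on $X$ and is a smooth K\"ahler form near $x$.
\end{enumerate}
\end{theorem}

Since curves in a limit give spheres in $X$, Theorem~\ref{thm:main} yields a curvature estimate under a purely cohomological hypothesis. It also applies to compact manifolds, with a constant independent of their diameter and topology.

\begin{corollary}\label{cor:uniform}
Given $n$, $\Lambda>0$ and $0<\tau<\tau'$, there exists $C$ with the following property. Let $(X,\omega_0)$ be a complete K\"ahler manifold of dimension $n$ with $|\Rm|\le\Lambda$ and injectivity radius at least $\Lambda^{-1}$. Assume that
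\[
 \int_{S^2}f^*\omega_0\ge\tau'\int_{S^2}f^*\Ric(\omega_0)
\]
for every smooth map $f:S^2\to X$ with $\int_{S^2} f^*\omega_0>0$. Then the flow exists on $[0,\tau]$ and satisfies $|\Rm|\le C$ there. In particular, $T=\infty$ if $[\omega_0]$ or $c_1(X)$ vanishes on $\pi_2(X)$.
\end{corollary}

The bound on the injectivity radius cannot be dropped. A metric of finite area on $\mathbb C$ with a hyperbolic cusp becomes singular in finite time; see \cite[Section 1]{LZ}.

A second application is to compact K\"ahler laminations. By this we mean a compact metrizable space laminated by complex $n$-manifolds, with a leafwise K\"ahler form whose leafwise derivatives are all continuous.

\begin{corollary}\label{cor:lamination}
On a compact K\"ahler lamination, let $T$ be the supremum of the times up to which the flows on all leaves exist with a common curvature bound. Then \eqref{eq:main} holds with $Y$ ranging over the leaves, and the infimum is attained if $T<\infty$. In particular, $T=\infty$ if no leaf contains a rational curve.
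\end{corollary}

The proof begins with the fact that the existence time depends only on the class. Let $T=1$, and let $\alpha$ be the limiting class. As in the base-point-free theorem, we consider the classes $2\omega_0+m\alpha$. They all have the same existence time, and for large $m$ they are large on every subvariety on which $\alpha$ is nontrivial. Following Demailly \cite{Dem93}, we create a potential with a large pole at a given point and bound the volume of its polar set. If the pole is not isolated, it lies on a projective variety. A vanishing argument modelled on Kawamata \cite{Kaw} and Cao-H\"oring \cite{CH} then gives a rational curve.

If the pole is isolated, an algebraic proof would apply Nadel vanishing to produce sections. A transcendental class has no sections, and the new idea is to use the flow in their place. An isolated pole lets us choose a K\"ahler form in the class which contains a large Euclidean ball; this construction is familiar from the work of Witt Nystr\"om \cite{WN}. Perelman's pseudolocality theorem keeps the ball open up to the singular time, so $\alpha$ is positive near the point. If this happened at every point of every limit, the flow would extend past time $1$.

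Two questions are not settled here. We do not construct the contraction of the extremal curves on a noncompact manifold, and we do not prove that the limits at infinity can be omitted from \eqref{eq:main}.

Section~\ref{sec:basic} fixes the notation and studies the subvarieties on which $\alpha$ is trivial. The pseudolocality argument is in Section~\ref{sec:pseudo}. We construct the singular potentials in Section~\ref{sec:potential} and bound their polar sets in Section~\ref{sec:volume}. Rational curves are produced in Section~\ref{sec:subadjunction}, and the results above are proved in Section~\ref{sec:proof}.

\section{Basic estimates}\label{sec:basic}

The Riemannian metric of a K\"ahler form $\omega$ is $g=2\omega(\cdot,J\cdot)$, so that \eqref{eq:flow} becomes $\partial_tg=-2\Ric_g$. For a K\"ahler form $H$, a quasi-plurisubharmonic function $u$ is \emph{$H$-psh} if $H+\ddbar u\ge0$. If $u$ is also bounded, we write $\MA(u)=(H+\ddbar u)^n$.

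The Lelong number $\nu(u,y)$ is normalized so that $\log|z|^2$ has Lelong number one at the origin. The multiplier ideal $\II(u)$ consists of the holomorphic germs $f$ for which $|f|^2e^{-u}$ is locally integrable. Its zero set is denoted by $Z(u)$.

We write $\rmax$ for the regularized maximum of \cite[Section I.5]{DemBook}. It is smooth, differs from the maximum by at most $1$, and does not depend on an argument which is smaller than another by at least $2$. It preserves lower bounds for $\ddbar$, including strict ones.

\subsection{Bounded geometry}

Let $(Y,\omega)$ be a limit of $X$. Every point $x$ of $X$ or $Y$ is the center of a holomorphic chart $z_x$ onto the ball of radius $4$, in which the metric is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives of each order \cite[Theorem 9]{WY}. We use two consequences.

\begin{enumerate}[label=\textup{(B\arabic*)}]
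\item For every compact set $Q\subset Y$ and every $a\ge0$, there is $b\in C_c^\infty(Y)$ such that $-a\le b\le0$, $b=-a$ on $Q$, and $\ddbar b\ge-\frac12\omega$. Indeed, the distance function has a smoothing with bounded gradient and Hessian, and we compose it with a slowly varying function.
\item An irreducible closed analytic subset $V\subset Y$ of dimension $d\ge1$ with $\int_V\omega^d\le D$ is compact, and its diameter is bounded in terms of $D$. Indeed, $V$ is connected, and by Lelong's inequality it has a definite volume in each unit ball centered on it.
\end{enumerate}

\subsection{The limiting class}

Let $C_b^\infty$ denote the smooth tensors each of whose covariant derivatives is bounded. For closed real $(1,1)$-forms in $C_b^\infty$, write $\beta\sim\beta'$ if $\beta-\beta'=\ddbar F$ with $F\in C_b^\infty$. Such a form is \emph{uniformly K\"ahler} if it is bounded below by $c\,\omega_0$ for some $c>0$. Put $\rho=\Ric(\omega_0)$. The Ricci form of any uniformly K\"ahler form is equivalent to $\rho$.

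\begin{theorem}[Lott-Zhang {\cite[Section 3 and Theorem 4.1]{LZ}}]\label{thm:LZ}
Let $\omega'$ be uniformly K\"ahler. The flow $\omega'(t)$ starting from $\omega'$ exists, with bounded curvature, exactly for those $t\ge0$ for which $\omega'-t\rho$ is equivalent to a uniformly K\"ahler form. For these $t$, the form $\omega'(t)$ is uniformly K\"ahler and $\omega'(t)\sim\omega'-t\rho$.
\end{theorem}

The statement in \cite{LZ} is for the normalized flow on a connected manifold. The normalization is a rescaling, and the estimates there depend only on the bounds for the data, so they hold uniformly over the components.

Until the proof of Theorem~\ref{thm:main}, we assume $T<\infty$ and rescale so that $T=1$. Set
\[
 \alpha=\omega_0-\rho,\qquad
 H_m=\omega_0+(m+1)\,\omega\Bigl(\frac m{m+1}\Bigr),\qquad m=1,2,\ldots
\]
Then $H_m\ge\omega_0$ and $H_m\sim2\omega_0+m\alpha$. Moreover,
\begin{equation}\label{eq:class}
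 H_m-t\rho\sim(2-t)\omega_0+(m+t)\alpha
 =(m+2)\Bigl(\omega_0-\frac{m+t}{m+2}\,\rho\Bigr).
\end{equation}
By Theorem~\ref{thm:LZ}, the flow from any uniformly K\"ahler form equivalent to $H_m$ exists on $[0,2)$.

After taking a diagonal subsequence, all the forms $H_m$ and their potentials pass to a given limit $(Y,\omega,y)$. We regard the resulting forms as part of the limit and keep the notation. Thus, on $Y$,
\begin{equation}\label{eq:Hm}
 \alpha=\omega-\Ric(\omega),\qquad H_m\in C_b^\infty,\qquad
 H_m\ge\omega,\qquad H_m\sim2\omega+m\alpha.
\end{equation}
A rational curve $\Sigma\subset Y$ is extremal precisely when $\int_\Sigma\alpha=0$ and $-K_Y\cdot\Sigma\le2n$.

\subsection{Null subvarieties}

An irreducible analytic subset $V\subset Y$ of dimension $d\ge1$ is called \emph{null} if it is compact and $\int_V\alpha\wedge\omega^{d-1}=0$. We allow $V=Y$.

\begin{lemma}\label{lem:null}
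Let $(Y,\omega,y)$ be a limit.
\begin{enumerate}
\item For every $D>0$ there is $m$ such that every irreducible closed analytic subset $V\ni y$ of dimension $d\ge1$ with $\int_VH_m^d\le D$ is null.
\item If $V$ is null and $f:E\to V$ is a holomorphic map from a compact K\"ahler manifold, then $f^*\alpha=0$ in $H^2(E,\mathbb R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Consider all irreducible $V\ni y$ of dimension $d$ with $\int_V\omega^d\le D$. By (B2), they lie in a fixed compact manifold with boundary $U\subset Y$. Their classes form a bounded subset of the integral lattice in $H_{2d}(U,\mathbb R)$. Hence the numbers $\int_V\alpha\wedge\omega^{d-1}$ take finitely many values. They are nonnegative, since $H_m>0$ for every $m$. If $\int_VH_m^d\le D$, then $V$ belongs to this family, and
\[
 m\int_V\alpha\wedge\omega^{d-1}\le\int_VH_m\wedge\omega^{d-1}\le\int_VH_m^d\le D.
\]
For large $m$ this excludes every positive value.

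(ii) Let $\widetilde V\to V$ be a resolution by blow-ups. On $\widetilde V$, the class of $\omega$ is the sum of a K\"ahler class $\widetilde\omega$ and an effective real divisor. The classes of $\omega$ and $\alpha$ are nef. Replacing one factor at a time, we obtain
\[
 0=\alpha\cdot\omega^{d-1}\ge\alpha\cdot\widetilde\omega^{d-1}\ge0.
\]
A nef class contains a closed positive current, and here that current has zero mass. So $\alpha=0$ on $\widetilde V$.

Assume $E$ is connected, and let $E'$ be a K\"ahler resolution of a component of $E\times_V\widetilde V$ which maps onto $E$. Then $\alpha=0$ on $E'$. Pullback by a surjection of compact K\"ahler manifolds is injective on real cohomology, so $f^*\alpha=0$.
\end{proof}

\section{A pseudolocality theorem of Perelman}\label{sec:pseudo}

We use Perelman's theorem \cite[Theorem 10.3]{Perelman} in the form proved by Lu.

\begin{theorem}[{\cite[Theorem 1.2]{Lu}}]\label{thm:pseudo}
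For every $v_0>0$ there is $\eps_0=\eps_0(n,v_0)>0$ with the following property. Let $g(t)$, $0\le t\le t_1\le(\eps_0r)^2$, be a complete Ricci flow of real dimension $2n$ with bounded curvature. Suppose that, at time $0$, the ball $B(x,r)$ has $|\Rm|\le r^{-2}$ and volume at least $v_0r^{2n}$. Then $|\Rm|\le(\eps_0r)^{-2}$ on $B_{g(t)}(x,\eps_0r)$ for all $t\le t_1$.
\end{theorem}

Given $R>0$, say that a metric $g$ is \emph{$\delta$-flat at $x$} if there is an embedding $e$ of the closed Euclidean ball of radius $2R$ in $\mathbb R^{2n}$ such that $e(0)=x$ and $\|e^*g-g_{\mathrm{euc}}\|_{C^2}\le\delta$.

\begin{lemma}\label{lem:pseudo}
There are $R,\delta>0$, depending only on $n$, such that the following holds. Let $\omega'(t)$, $0\le t\le t_1\le2$, be a complete K\"ahler-Ricci flow with bounded curvature, whose initial metric is $\delta$-flat at $x$. Then
\[
 |\Rm|\le1,\qquad\omega'(t)\ge\tfrac12\omega'(0)
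\]
on the initial unit ball about $x$, for all $t\le t_1$.
\end{lemma}

\begin{proof}
Let $v_0$ be half the volume of the Euclidean unit ball. Choose $R$ so large that $\eps_0R\ge10$ and that a curvature bound $(\eps_0R)^{-2}$ changes the metric by a factor less than $2$ in time $2$. For small $\delta$, Theorem~\ref{thm:pseudo} applies with $r=R$. As long as $\omega'(t)\le2\omega'(0)$ on the initial unit ball, this ball lies in $B_{g'(t)}(x,\eps_0R)$. The curvature bound then makes the inequality strict, so it persists up to time $t_1$. The lower bound follows in the same way.
\end{proof}

We fix these constants $R$ and $\delta$. The next proposition is where the flow enters the proof.

\begin{proposition}\label{prop:pseudo}
There is a limit $(Y,\omega,y)$ on which no K\"ahler form $H_m+\ddbar u$, with $m\ge1$ and $u\in C_c^\infty(Y)$, is $0$-flat at $y$.
\end{proposition}

\begin{proof}
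Suppose that every limit carries such a form.

\smallskip\noindent\emph{Step 1.}
We claim that there is $\Lambda$ with the following property. For every $x\in X$ there are $m_x\le\Lambda$ and $u_x\in C_c^\infty(B(x,\Lambda))$ such that
\begin{equation}\label{eq:uniform}
 \|u_x\|_{C^5}\le\Lambda,\qquad H_{m_x}+\ddbar u_x\ge\Lambda^{-1}\omega_0,
\end{equation}
and $H_{m_x}+\ddbar u_x$ is $\frac\delta2$-flat at $x$.

Otherwise, choose $x_i$ at which this fails for $\Lambda=i$. Pass to a limit $(Y,\omega,y)$ of $(X,\omega_0,x_i)$, with approximating embeddings $\Psi_i$, and let $m$ and $u$ be given by the assumption. Extend $u\circ\Psi_i^{-1}$ by zero. The forms $H_m+\ddbar(u\circ\Psi_i^{-1})$ converge smoothly to $H_m+\ddbar u$, and they equal $H_m$ outside $\Psi_i(\operatorname{supp}u)$. So the property holds at $x_i$ for large $i$, with a fixed $\Lambda$. This is a contradiction.

\smallskip\noindent\emph{Step 2.}
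By \eqref{eq:uniform}, the forms in Step 1 are bounded above by a fixed multiple of $\omega_0$. Hence there is $r>0$ such that their unit balls about $x$ contain $B_{g_0}(x,4r)$. Choose a maximal $r$-separated subset of $X$. By bounded geometry, it can be divided into finitely many subsets $P_1,\dots,P_k$ such that distinct points of $P_j$ are at distance greater than $3\Lambda$, and $m_x$ has a constant value $m_j$ on $P_j$.

The functions $u_x$, $x\in P_j$, have disjoint supports, so their sum is bounded in $C^5$. By convolution in the uniform charts, we can approximate this sum in $C^4$ by a function $u_j\in C_b^\infty$. For a close enough approximation, the form
\[
 \omega_j=H_{m_j}+\ddbar u_j\ge(2\Lambda)^{-1}\omega_0
\]
is $\delta$-flat at each $x\in P_j$, and its unit ball about $x$ contains $B_{g_0}(x,2r)$.

\smallskip\noindent\emph{Step 3.}
The flow $\omega_j(t)$ from $\omega_j$ exists on $[0,2)$, by \eqref{eq:class}. Lemma~\ref{lem:pseudo} gives $\omega_j(t)\ge(4\Lambda)^{-1}\omega_0$ on $B_{g_0}(x,2r)$ for $x\in P_j$ and all $t<2$. These balls cover $X$, and each $\omega_j(t)$ is positive everywhere. Therefore
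\[
 (4\Lambda)^{-1}\omega_0\le\sum_{j=1}^k\omega_j(t)
 \sim k(2-t)\omega_0+\Bigl(kt+\sum_{j=1}^km_j\Bigr)\alpha.
\]
Choose $t<2$ with $k(2-t)\le(8\Lambda)^{-1}$, and subtract $k(2-t)\omega_0$. It follows that $\alpha=\omega_0-\rho$ is equivalent to a uniformly K\"ahler form. By Theorem~\ref{thm:LZ}, this contradicts $T=1$.
\end{proof}

\section{Singular potentials}\label{sec:potential}

In this section and the next, $(Y,\omega,y)$ is a limit and $H\in C_b^\infty$ is a K\"ahler form on $Y$ with $H\ge\omega$. It is essential that the constants $\kappa$, $C_0$, $\nu_0$ and $D$ below do not depend on $H$.

We use the comparison principle of Bedford and Taylor \cite{BT}. If $u$ and $w$ are bounded $H$-psh functions and $\{u<w\}$ is relatively compact, then
\begin{equation}\label{eq:comparison}
 \int_{\{u<w\}}\MA(w)\le\int_{\{u<w\}}\MA(u).
\end{equation}

\begin{lemma}\label{lem:envelope}
For every $\nu>0$ there is $\kappa=\kappa(n,\nu)$ with the following property. If $\kappa<\int_YH^n\le\infty$, then there are bounded $H$-psh functions $u_j\le0$, each with compact support, such that
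\begin{equation}\label{eq:mass}
 \int_{\{u_j<0\}}\MA(u_j)\le\kappa,
\end{equation}
and $u_j$ converges in $L^1_{\mathrm{loc}}$ to an $H$-psh function $\phi\le0$ with $\nu(\phi,y)\ge\nu$.
\end{lemma}

\begin{proof}
Let $z=z_y$ and $B_r=\{|z|<r\}$. The Chern-Levine-Nirenberg inequality is scale invariant, and states that
\[
 \int_{\overline B_r}(\ddbar w)^n\le c_n\bigl(\operatorname{osc}_{B_{2r}}w\bigr)^n
\]
for bounded plurisubharmonic $w$. Put $\sigma=1+2\nu\log2$ and $\kappa=c_n(\sigma+1)^n$. Fix a compact set $Q\subset Y$ with $\int_QH^n>\kappa$. Write $H=\ddbar h$ on $B_3$ with $h(y)=0$, and take $r<1/2$ so small that $|h|\le1/2$ on $B_{2r}$.

For $a\ge0$, let $u_{r,a}$ be the supremum of the $H$-psh functions $u\le0$ such that $u\le-a$ on $B_r$. Its upper semicontinuous regularization is a competitor, so $u_{r,a}$ is $H$-psh. By (B1), it has compact support and satisfies $u_{r,a}\ge-a$. Balayage on small balls \cite{BT} shows that $\MA(u_{r,a})=0$ on $\{u_{r,a}<0\}\setminus\overline B_r$.

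Let $s(a)=a+\sup_{B_{2r}}u_{r,a}$, which is the oscillation of $u_{r,a}$ on $B_{2r}$. Since $|u_{r,a}-u_{r,a'}|\le|a-a'|$, the function $s$ is continuous, and $s(0)=0$. Whenever $s(a)\le\sigma$, we have by \eqref{eq:comparison}
\begin{equation}\label{eq:deficit}
 \int_{\{u_{r,a}<0\}}H^n\le\int_{\{u_{r,a}<0\}}\MA(u_{r,a})
 \le\int_{\overline B_r}\MA(u_{r,a})\le\kappa.
\end{equation}
In this case $\sup_Qu_{r,a}=0$. Since $Y$ is connected, the nonpositive $H$-psh functions with this normalization form a precompact set in $L^1_{\mathrm{loc}}$. As $u_{r,a}=-a$ on $B_r$, the inequality $s(a)\le\sigma$ must fail for large $a$. We can therefore choose $a$ with $s(a)=\sigma$. Write $u_r=u_{r,a}$.

The function $\xi\mapsto\sup_{|z|<e^\xi}(u_r+h)$ is convex. Between $\log r$ and $\log2r$ it increases by at least $\sigma-1=2\nu\log2$. Its slope is thus at least $2\nu$ for $\xi\ge\log2r$, and
\[
 u_r\le\nu\log|z|^2+2\sup_{B_2}|h|\qquad\text{for }2r\le|z|<1.
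\]
Take a sequence $r_j\to0$ along which $u_{r_j}$ converges in $L^1_{\mathrm{loc}}$. The limit has Lelong number at least $\nu$ at $y$, and \eqref{eq:mass} follows from \eqref{eq:deficit}.
\end{proof}

The next lemma is a form of Demailly's regularization theorem \cite{Dem92}. We include the gluing argument to show that its constant is uniform.

\begin{lemma}\label{lem:regularization}
There is an integer $C_0\ge2$, depending only on the bounds for the geometry of $\omega$, with the following property. For every $H$-psh function $\phi\le0$, there is a quasi-plurisubharmonic function $v\le0$ such that
\begin{enumerate}
\item $\ddbar v\ge-\frac12H$, and $v$ is smooth outside $Z(\phi)$;
\item locally, $v=C_0^{-1}\log\sum_l|f_l|^2+O(1)$, where the $f_l$ generate $\II(\phi)$;
\item locally, $v\ge\frac12\phi-O(1)$;
\item $\nu(v,y)\ge(\nu(\phi,y)-n)/C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
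Choose a uniformly locally finite family of uniform charts $z_i$ such that the sets $\{|z_i|<1\}$ cover $Y$. On $B_i=\{|z_i|<3\}$, write $H=\ddbar h_i$, with $h_i$ bounded independently of $i$. Define
\[
 w_i(q)=\log\sup\Bigl\{|f(q)|^2e^{-h_i(q)}:
 f\in\OO(B_i),\ \int_{B_i}|f|^2e^{-\phi-h_i}\omega^n\le1\Bigr\}.
\]
Then $w_i$ is $H$-psh and smooth outside $Z(\phi)$. By \cite[Proposition 3.1]{Dem92} and its proof, locally $w_i=\log\sum_l|f_l|^2+O(1)$ and $w_i\ge\phi-O(1)$, and the Lelong numbers of $w_i$ are at least those of $\phi$ minus $n$. The mean value inequality bounds $w_i$ above on $\{|z_i|\le2\}$, independently of $i$.

We claim that
\begin{equation}\label{eq:overlap}
 w_i\le w_j+C_1\qquad\text{on }\{|z_i|\le2\}\cap\{|z_j|\le2\},
\end{equation}
with $C_1$ independent of $H$ and $\phi$. Let $q$ be a point of this set. Choose a ball $B'=\{|z_q|<r_1\}$ of uniform radius contained in $B_i\cap B_j$. Define $w'(q)$ by the formula above, with $B'$ in place of $B_i$. This number does not depend on the potential of $H$, because two potentials on $B'$ differ by $\log|g|^2$ for a nowhere vanishing holomorphic function $g$. Restriction gives $w_i(q)\le w'(q)$.

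Conversely, let $f$ be a competitor on $B'$. Let $\chi\in C_c^\infty(B')$ equal one on the concentric ball of half the radius and have uniformly bounded gradient. Solve $\overline\partial U=f\,\overline\partial\chi$ on $B_j$ by H\"ormander's theorem, with the plurisubharmonic weight
\[
 \phi+h_j+n\log|z_j-z_j(q)|^2+|z_j|^2.
\]
The last two terms are uniformly bounded on the support of $\overline\partial\chi$ and uniformly bounded above on $B_j$. The logarithmic term forces $U(q)=0$. So $\chi f-U$ is holomorphic on $B_j$, takes the value $f(q)$ at $q$, and has uniformly bounded norm. Hence $w'(q)\le w_j(q)+C_1$, which proves \eqref{eq:overlap}.

Now set
\[
 \psi=\rmax_{\{i:\,|z_i|<2\}}\bigl(w_i-(C_1+1)|z_i|^2\bigr).
\]
By \eqref{eq:overlap}, the $i$-th argument plays no role near $\{|z_i|=2\}$. Therefore $\psi$ is smooth outside $Z(\phi)$, is bounded above, and differs from each $w_i$ by a locally bounded function. It also satisfies $\ddbar\psi\ge-H-C_2\omega\ge-(1+C_2)H$, with $C_2$ uniform. Take an integer $C_0\ge2(1+C_2)$ and put $v=(\psi-\sup\psi)/C_0$.
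\end{proof}

\begin{lemma}\label{lem:flat}
There is $\nu_0=\nu_0(n)$ with the following property. Let $v$ be given by Lemma~\ref{lem:regularization}. If $y$ is an isolated point of $Z(\phi)$ and $\nu(v,y)>\nu_0$, then there is $u\in C_c^\infty(Y)$ such that $H+\ddbar u$ is K\"ahler and $0$-flat at $y$.
\end{lemma}

\begin{proof}
Choose a smooth, radial, strictly plurisubharmonic function $\Phi$ on $\mathbb C^n$ which has logarithmic growth and equals $|\zeta|^2$ on $\{|\zeta|\le R\}$. Choose $\nu_0$ with $\Phi\le\nu_0\log(1+|\zeta|^2)$ on $\mathbb C^n$. With our normalization, $\{|\zeta|\le R\}$ is a Euclidean ball of radius $2R$ for $\ddbar\Phi$.

Let $z=z_y$, and take $r$ so small that $Q=\{|z|\le r\}$ meets $Z(\phi)$ only at $y$. Write $H=\ddbar h$ near $Q$, and put
\[
 w_s=\Phi(z/s)+\nu_0\log s^2-c-h,\qquad0<s\le r.
\]
Since $w_s\le\nu_0\log(s^2+|z|^2)-c-h$, we can fix $c$, independent of $s$, such that $w_s<v-2$ near $\partial Q$. On $\{|z|\le Rs\}$ we have
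\[
 w_s\ge\nu_0\log s^2-C,\qquad v\le\nu(v,y)\log s^2+C.
\]
So $w_s>v+2$ there for small $s$. Fix such an $s$, and let $v'$ equal $\rmax(v,w_s)$ on $Q$ and $v$ elsewhere. Then $H+\ddbar v'$ is a smooth K\"ahler form on $Q$, and it is $0$-flat at $y$.

Let $M=\sup_Yv'+2$. Take $b$ as in (B1), with $a>M+2-\inf_Qv'$, and set $u=\rmax(v'-M,b)$. Then $u=v'-M$ on $Q$. We have $u=b$ near the remaining points of $Z(\phi)$, and $u=0$ outside the support of $b$. Thus $u\in C_c^\infty(Y)$ and $H+\ddbar u>0$.
\end{proof}

\section{Volume bound for polar sets}\label{sec:volume}

The following estimate takes the place of the self-intersection inequality of \cite{Dem93}, which is cohomological and is not available on a noncompact manifold.

\begin{proposition}\label{prop:volume}
Let $\phi$ be given by Lemma~\ref{lem:envelope}. Every irreducible component $V$ of $Z(\phi)$ of dimension $d\ge1$ satisfies
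\[
 \int_VH^d\le D:=(2C_0)^n\kappa.
\]
\end{proposition}

\begin{proof}
Let $v$ be the function associated with $\phi$ by Lemma~\ref{lem:regularization}. Let $p=n-d$, and let $U$ be the complement of the other components of $Z(\phi)$. Fix $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$, and put
\[
 v_k=\max(v,-k),\qquad\Theta=\tfrac12H+\ddbar v,\qquad
 \Theta_k=\tfrac12H+\ddbar v_k.
\]
These currents are positive.

\smallskip\noindent\emph{Step 1.}
The set $Q_k=\operatorname{supp}\chi\cap\{v\le-k\}$ is compact. On it, Lemma~\ref{lem:regularization}(iii) gives $\phi\le-2k+C$, with $C$ independent of $k$. Fix $k>C+2$. By Hartogs' lemma, for large $j$,
\[
 u_j<-k-1=v_k-1\qquad\text{on }Q_k.
\]
The set $\{u_j<v_k-1\}$ lies in $\{u_j<0\}$, which is relatively compact. So \eqref{eq:comparison} and \eqref{eq:mass} give $\int_{Q_k}\MA(v_k)\le\kappa$. Since
\[
 \MA(v_k)=(\tfrac12H+\Theta_k)^n\ge2^{-d}H^d\wedge\Theta_k^p,
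\]
we obtain
\begin{equation}\label{eq:truncated}
 \int_{\{v\le-k\}}\chi\,H^d\wedge\Theta_k^p\le2^d\kappa.
\end{equation}

\smallskip\noindent\emph{Step 2.}
On $U$, the function $v$ is locally bounded outside the set $V$, which has codimension $p$. By \cite[Section III.4]{DemBook}, the current $\Theta^p$ is well defined on $U$ and $\Theta_k^p\to\Theta^p$. The Lelong number of $v$ at each point of $V$ is at least $1/C_0$, by Lemma~\ref{lem:regularization}(ii). The comparison theorem for Lelong numbers and Siu's decomposition \cite[Sections III.7 and III.8]{DemBook} therefore give
\[
 \mathbf 1_V\Theta^p\ge(2\pi/C_0)^p[V]\qquad\text{on }U.
\]
As $\Theta_k=\Theta$ on the open set $\{v>-k\}$, we have
\[
 \mathbf 1_{\{v\le-k\}}\Theta_k^p=\Theta_k^p-\mathbf 1_{\{v>-k\}}\Theta^p
 \longrightarrow\mathbf 1_V\Theta^p.
\]
Letting $k\to\infty$ in \eqref{eq:truncated} yields $\int_V\chi H^d\le2^dC_0^p\kappa\le D$. Finally, let $\chi$ increase to one on $U$, and note that $V\setminus U$ has measure zero in $V$.
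\end{proof}

\section{A subadjunction lemma}\label{sec:subadjunction}

We use the Kawamata-Viehweg vanishing theorem in the following form, valid for analytic spaces by \cite[Theorem 3.7]{Nakayama}. Let $\mu$ be a projective morphism from a complex manifold $M$. Let $\Delta$ be a simple normal crossing $\mathbb Q$-divisor with coefficients in $[0,1)$, and let $G$ be a line bundle such that $G-K_M-\Delta$ is $\mu$-ample. Then $R^i\mu_*\OO(G)=0$ for $i>0$.

We also use the bend-and-break theorem of Miyaoka and Mori \cite{MM}; see \cite[Theorem 3.6]{Debarre}. Let $W$ be a projective variety of dimension $d$ with an ample divisor $L$, and let $\Gamma$ be a smooth curve in its smooth locus with $K_W\cdot\Gamma<0$. Then through every point of $\Gamma$ there is a rational curve $\ell$ with
\begin{equation}\label{eq:MM}
 L\cdot\ell\le2d\,\frac{L\cdot\Gamma}{-K_W\cdot\Gamma}.
\end{equation}

\begin{lemma}\label{lem:subadjunction}
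Let $(Y,\omega,y)$ be a limit, let $H=H_m$, and put $\eps=1/(2n)$. Let $\phi$ and $v$ be as in Lemma~\ref{lem:regularization}. Suppose that every component of $Z(\phi)$ through $y$ of positive dimension is null, and that $Z(\eps v)$ has positive dimension at $y$. Then an extremal curve passes through $y$.
\end{lemma}

\begin{proof}
\emph{Step 1.}
Since $Z(\eps v)\subset Z(\phi)$, all the components of $Z(\phi)$ through $y$ have positive dimension. Their union $N$ is therefore compact. Over a relatively compact neighborhood $U$ of $N$, take a log resolution $\mu:\widetilde U\to U$ of $\II(\phi)$, by finitely many blow-ups with smooth centers over $Z(\phi)$. Write
\[
 \II(\phi)\cdot\OO_{\widetilde U}=\OO\Bigl(-\sum_id_iE_i\Bigr),\qquad
 K_{\widetilde U}=\mu^*K_Y+\sum_ik_iE_i,
\]
where the sums are finite and $d_i>0$. After shrinking $U$, there are rational numbers $\delta_i>0$ such that $\frac12\mu^*H-2\pi\sum\delta_iE_i$ is a K\"ahler class and $-\sum\delta_iE_i$ is $\mu$-ample. Both conditions are open in the $\delta_i$.

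By Lemma~\ref{lem:regularization}(i) and (ii), the class $\frac12\mu^*H-2\pi\sum(d_i/C_0)E_i$ contains a positive current with locally bounded potentials. So it has nonnegative degree on every compact curve. Put $a_i=d_i/C_0+\delta_i$.

Let $I$ be the set of $i$ for which $\mu(E_i)$ contains $y$ and has positive dimension. Define
\[
 \lambda=\min_{i\in I}\frac{k_i+1}{a_i}.
\]
The set $Z(\eps v)\cap U$ is the union of those $\mu(E_i)$ with $\eps d_i/C_0\ge k_i+1$. By hypothesis, one of these indices lies in $I$, so $0<\lambda<\eps$. After perturbing the $\delta_i$, we may assume that the minimum is attained by a single divisor $E$. Its image $W=\mu(E)$ is an irreducible subset of $Z(\phi)$ containing $y$, so it lies in a null component. In particular, $W$ and $E$ are compact, and $1\le d:=\dim W\le n-1$.

\smallskip\noindent\emph{Step 2.}
Put $L=-K_Y$. By Lemma~\ref{lem:null}(ii), the class of $\alpha$ vanishes on $E$. Hence $\frac12\mu^*H$ and $2\pi\mu^*L$ define the same class on $E$, by \eqref{eq:Hm}. It follows that $\mu^*L-\sum\delta_iE_i$ restricts to a rational K\"ahler class on $E$. Thus $E$ is projective, and
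\begin{equation}\label{eq:ample}
 A:=\Bigl(2\mu^*L-\sum_ia_iE_i\Bigr)\Big|_E
\end{equation}
is the sum of an ample class and a nef class. So $A$ is ample.

Let $\widehat W$ be the normalization of $W$, and let $f:E\to\widehat W$ be the induced map. Then $\widehat W$ is Moishezon. For every irreducible subvariety $V\subset W$ of dimension $e\ge1$, Lemma~\ref{lem:null}(ii), applied to a resolution of $V$, gives
\[
 L^e\cdot V=(2\pi)^{-e}\int_V\omega^e>0.
\]
The Nakai-Moishezon criterion holds on Moishezon spaces \cite[Theorem 3.11]{Kollar}, so $L$ is ample on $\widehat W$.

\smallskip\noindent\emph{Step 3.}
Write $\sum_i(\lambda a_i-k_i)E_i=E+B$, and set
\[
 G=-\lfloor B\rfloor,\qquad\Delta=B-\lfloor B\rfloor,\qquad
 P=\mu^*L-\lambda\sum_ia_iE_i.
\]
The divisor $E$ does not appear in $G$ or $\Delta$, and
\begin{equation}\label{eq:G}
 G-E=K_{\widetilde U}+\Delta+P,\qquad
 P|_E=(1-2\lambda)f^*L+\lambda A.
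\end{equation}
Since $P$ is $\mu$-ample, $R^1\mu_*\OO(G-E)=0$. So the restriction map $\mu_*\OO(G)\to\mu_*\OO_E(G)$ is surjective.

Regard sections of $\OO(G)$ as meromorphic functions. The positive part of $G$ is exceptional, so $\mu_*\OO(G)\subset\OO_U$. By the surjectivity, every germ of $f_*\OO_E(G)$ is then the pullback of a holomorphic function on $\widehat W$. In other words, $\mathcal J=f_*\OO_E(G)$ is an ideal of $\OO_{\widehat W}$. A divisor $E_i$ with negative coefficient in $G$ satisfies $\lambda a_i\ge k_i+1$ and $E_i\ne E$. Hence $i\notin I$, and $\mu(E_i)$ does not contain $W$. Therefore $\mathcal J=\OO_{\widehat W}$ at a general point.

\smallskip\noindent\emph{Step 4.}
Let $A_1,\dots,A_{d-1}$ be general members of a very ample linear system on $\widehat W$. Put $\Gamma=A_1\cap\dots\cap A_{d-1}$ and $S=f^{-1}(\Gamma)$; if $d=1$, then $\Gamma=\widehat W$. By Bertini's theorem, $\Gamma$ is a smooth curve in the smooth locus of $\widehat W$. Each $S_j=f^{-1}(A_1\cap\dots\cap A_j)$ is smooth and transverse to the divisors $E_i\ne E$. We set $S_0=E$.

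By \eqref{eq:G} and adjunction, $G-f^*A_{j+1}-K_{S_j}-\Delta$ is $f$-ample on $S_j$. The vanishing theorem shows that $f_*\OO_{S_j}(G)\to f_*\OO_{S_{j+1}}(G)$ is surjective for each $j$. Consequently,
\begin{equation}\label{eq:pushforward}
 f_*\OO_S(G)=\mathcal J\cdot\OO_\Gamma=\OO_\Gamma(-\Xi)
\end{equation}
for an effective divisor $\Xi$ on $\Gamma$. Adjunction also gives
\[
 G|_S+f^*K_\Gamma=K_S+\Delta|_S+\lambda A|_S
 +f^*\Bigl(\bigl(K_{\widehat W}+(1-2\lambda)L\bigr)\big|_\Gamma\Bigr).
\]
Suppose that $(K_{\widehat W}+(1-2\lambda)L)\cdot\Gamma\ge0$. Then the last two terms have ample sum, and $H^1(S,G+f^*K_\Gamma)=0$. By \eqref{eq:pushforward} and the Leray spectral sequence, $H^1(\Gamma,K_\Gamma-\Xi)=0$. But this space is dual to $H^0(\Gamma,\OO(\Xi))\ne0$. Hence
\[
 -K_{\widehat W}\cdot\Gamma>(1-2\lambda)L\cdot\Gamma>\frac{n-1}n\,L\cdot\Gamma.
\]

Since $d\le n-1$, the estimate \eqref{eq:MM} gives a rational curve of $L$-degree at most $2n$ through a general point of $\widehat W$. The union of such curves is closed \cite[Lemma 3.7]{Debarre}, so one of them passes through a point over $y$. Its image $\Sigma\subset Y$ satisfies $-K_Y\cdot\Sigma\le2n$, and $\int_\Sigma\alpha=0$ by Lemma~\ref{lem:null}(ii).
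\end{proof}

\section{Proof of Theorem 1.1}\label{sec:proof}

The preceding sections combine to give the following alternative.

\begin{proposition}\label{prop:alternative}
Let $(Y,\omega,y)$ be a limit. Either an extremal curve passes through $y$, or there are $m\ge1$ and $u\in C_c^\infty(Y)$ such that $H_m+\ddbar u$ is K\"ahler and $0$-flat at $y$.
\end{proposition}

\begin{proof}
Let $\eps=1/(2n)$, and choose $\nu$ so large that
\begin{equation}\label{eq:nu}
 \frac1{C_0}\Bigl(\frac{\eps(\nu-n)}{C_0}-n\Bigr)>\nu_0.
\end{equation}
This determines $\kappa$ and $D\ge\kappa$, independently of $m$. Now choose $m$ by Lemma~\ref{lem:null}(i), and put $H=H_m$.

If $\int_YH^n\le\kappa$, then $Y$ is null. By Lemma~\ref{lem:null}(ii), $Y$ is a Fano manifold with $[\omega]=2\pi c_1(Y)$. Mori's theorem gives a rational curve through $y$ of anticanonical degree at most $n+1\le2n$ \cite[Theorem 3.4]{Debarre}, and this curve is extremal.

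Otherwise, let $\phi$ be given by Lemma~\ref{lem:envelope}, and let $v$ be its regularization from Lemma~\ref{lem:regularization}. By Proposition~\ref{prop:volume} and the choice of $m$, every component of $Z(\phi)$ through $y$ of positive dimension is null. By \eqref{eq:nu}, we have $\nu(\eps v,y)>n$, so $y\in Z(\eps v)$.

If $Z(\eps v)$ has positive dimension at $y$, Lemma~\ref{lem:subadjunction} gives an extremal curve through $y$. If $y$ is isolated in $Z(\eps v)$, apply Lemma~\ref{lem:regularization} again, to the $H$-psh function $\eps v$. The result has an isolated pole at $y$, with Lelong number greater than $\nu_0$ by \eqref{eq:nu}. Lemma~\ref{lem:flat} then provides $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first make no assumption on $T$. For $t<T$, the form $\omega_0-t\rho$ is equivalent to a uniformly K\"ahler form. This property passes to each limit $(Y,\omega)$. Integrating over a rational curve $\Sigma\subset Y$ gives
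\[
 \int_\Sigma\omega>2\pi t\,(-K_Y\cdot\Sigma).
\]
So $T$ is at most the infimum in \eqref{eq:main}, which proves the theorem if $T=\infty$.

If $T<\infty$, rescale so that $T=1$, and take the limit given by Proposition~\ref{prop:pseudo}. The second case of Proposition~\ref{prop:alternative} does not occur on it. It therefore contains a rational curve $\Sigma$ with $\int_\Sigma\omega=2\pi(-K_Y\cdot\Sigma)$ and $-K_Y\cdot\Sigma\le2n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:locus}]
Again let $T=1$. Suppose that both statements hold. Then $\psi$ is finite at $x$, so the current restricts to a nonzero positive measure on the normalization of the extremal curve $\Sigma$. Its mass is $\int_\Sigma\alpha=0$, a contradiction.

Suppose that (i) fails. Proposition~\ref{prop:alternative}, applied to $(X,\omega_0,x)$, gives a uniformly K\"ahler form $\omega'\sim H_m$ which is $0$-flat at $x$. Its flow exists on $[0,2)$ and can be written as
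\[
 \omega'(t)=\omega'-t\Ric(\omega')+\ddbar\varphi_t,\qquad
 \varphi_t=\int_0^t\log\frac{\omega'(s)^n}{(\omega')^n}\,ds.
\]
The scalar curvature is bounded below by the maximum principle, so $\varphi_t\le C$. By Lemma~\ref{lem:pseudo} and Shi's local derivative estimates, as $t\to2$ the functions $\varphi_t$ converge smoothly near $x$, and $\omega'(t)$ converges there to a K\"ahler form.

The functions $\varphi_t$ are uniformly quasi-plurisubharmonic and $X$ is connected. Hence a subsequence converges in $L^1_{\mathrm{loc}}(X)$. The limiting current is positive, and by \eqref{eq:class} it equals $(m+2)(\alpha+\ddbar\psi)$ for some $\psi$ which is bounded above. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
We first show that $T\ge\tau'$, allowing $X$ to be disconnected. Suppose that $T<\tau'$. By Shi's estimates \cite{Shi1}, the metric $\omega(t_0)$ has bounded geometry for small $t_0>0$. Its existence time is $T-t_0$. Theorem~\ref{thm:main} gives an extremal curve $\Sigma$ in a limit $Y$ of $(X,\omega(t_0))$. Put $l=-K_Y\cdot\Sigma>0$.

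Composing the normalization of $\Sigma$ with the approximating embeddings gives smooth maps $f_i:S^2\to X$ with
\[
 \int f_i^*\omega(t_0)\to2\pi l\,(T-t_0),\qquad
 \int f_i^*\Ric(\omega(t_0))\to2\pi l.
\]
In de Rham cohomology, $\Ric(\omega(t_0))=\rho$ and $\omega_0=\omega(t_0)+t_0\rho$. Hence $\int f_i^*\omega_0\to2\pi lT>0$ and $\int f_i^*\rho\to2\pi l$. For large $i$ this contradicts the hypothesis.

If no uniform constant existed, there would be manifolds $X_j$ satisfying the hypotheses, with $\sup_{X_j\times[0,\tau]}|\Rm|\to\infty$. Their disjoint union also satisfies the hypotheses, so its flow has bounded curvature on $[0,\tau]$. By uniqueness \cite{CZ}, this flow restricts to the flow on each $X_j$, a contradiction. The last assertion follows because the hypothesis then holds for every $\tau'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lamination}]
By compactness, the leaves are complete and have bounded geometry with uniform constants. Each leaf is a limit of itself, so Theorem~\ref{thm:main} bounds $T$ above by the ratio of any rational curve of negative canonical degree in a leaf.

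Suppose that $T<\infty$. By the definition of $T$, there are countably many leaves whose disjoint union $X$ has maximal existence time $T$. Let $\Sigma$ be an extremal curve in a limit $Y$ of $X$. The approximating embeddings, viewed as maps into the compact lamination, are equicontinuous. A subsequence converges to a map of $Y$ into a single leaf. In the lamination charts, this map is a local holomorphic isometry. The image of $\Sigma$ is a rational curve in that leaf with the same ratio, namely $T$.
\end{proof}

\end{document}
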